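\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\AAA}{\mathcal A}
\newcommand{\EEE}{\mathcal E}
\newcommand{\GGG}{\mathcal G}
\newcommand{\III}{\mathcal I}
\newcommand{\JJJ}{\mathcal J}
\newcommand{\LLL}{\mathcal L}
\newcommand{\NNN}{\mathcal N}
\newcommand{\PPP}{\mathcal P}
\newcommand{\WWW}{\mathcal W}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Countable Lebesgue spectrum for a Poincar\'e map of the horocycle flow on the modular surface}
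\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the spectrum of the Boca-Cobeli-Zaharescu map, the Poincar\'e map of the horocycle flow on the modular surface which generates the Farey sequences. We prove that it is Lebesgue with infinite multiplicity, as for the flow itself. In addition we prove that the correlations of Lipschitz observables decay at a polynomial rate. The proofs rest on three estimates for the number of primitive lattice points swept by a moving line, and on a criterion for absolute continuity which does not require square summable correlations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The horocycle flow is the classical example of a system which has zero entropy and yet has the spectrum of a chaotic one. O.~S.~Parasyuk proved in 1953 that its spectrum is countable Lebesgue (\cite{parasyuk}). It took some sixty years to show that, on compact surfaces, this property survives a smooth change of the speed of the flow (\cite{forni-ulcigrai,tiedra,ffk}). Passing to a Poincar\'e map is a far more violent change of time, and no general principle says what becomes of the spectrum. Indeed the horocycle flow is loosely Bernoulli (\cite{ratner-lb}), so it has measurable cross-sections whose return map is an irrational rotation (\cite{orw}). In the other direction, every ergodic map induces one with countable Lebesgue spectrum on a set built for the purpose (\cite{delarue,aft}). These constructions give no information on a cross-section which is prescribed by the geometry.

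On the modular surface such cross-sections are known explicitly. C.~Bonanno, A.~Del~Vigna and S.~Isola constructed one from the Farey tessellation, and proposed a study of the horocycle flow through the dynamics of its return maps (\cite{bdi}). They related their section to the earlier one of J.~S.~Athreya and Y.~Cheung (\cite{ath-che}), whose Poincar\'e map is
\[
V:\Omega\to\Omega,\qquad V(a,b)=\Big(b,\,-a+\Big\lfloor\frac{1+a}{b}\Big\rfloor b\Big),\qquad \Omega:=\{(a,b)\in(0,1]^2\,:\,a+b>1\}.
\]
This is the map with which F.~P.~Boca, C.~Cobeli and A.~Zaharescu generated the denominators of the Farey sequences (\cite{BCZ}). It preserves the probability measure $d\lambda=2\,da\,db$. The questions on its ergodic properties raised in \cite{BZ,ath-che} have been answered one at a time. Ergodicity and zero entropy were proved in \cite{ath-che}, and weak mixing by Cheung and A.~Quas (\cite{cheung-quas}). Very recently A.~Artiles, A.~Best and M.~Bordignon proved mixing, by a compactness argument which gives no rate (\cite{abb}).

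The aim of this paper is to determine the spectrum of $V$. We prove that \emph{$V$ has countable Lebesgue spectrum} (Theorem \ref{thm:main}). Thus $V$ is spectrally isomorphic to the time-one map of the horocycle flow and to a Bernoulli shift. We also prove that \emph{the correlations of Lipschitz observables decay polynomially} (Theorem \ref{thm:decay}). The exponent which we obtain is much smaller than $1/2$, so the first result does not follow from the second.

The starting point is an observation from \cite{cheung-quas}, also used in \cite{abb}: a small displacement of the initial point along the geodesic flow changes the index of a distant return, by the number of primitive lattice points in a thin rectangle. In Section \ref{sec:moving} we displace the point in both directions of $\Omega$. The shift of the index is then the number of primitive points under a random line, in a window which contains about $L$ of them. Section \ref{sec:shift} is devoted to the characteristic function of this shift. The critical size turns out to be $L^{-1/2}$, and we beat it by a power of $L$ in two senses. For large windows we do so in mean square over the frequency. For windows of logarithmic size we do so at each frequency, using the randomness supplied by the large primes.

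The decay of correlations is proved in Section \ref{sec:decay}, and the spectral theorem in Section \ref{sec:spectrum}. There a Hilbert space inequality turns the gain over $L^{-1/2}$ into an $L^1$ bound for the dyadic blocks of the Fourier series of a spectral measure. Neither of the two estimates suffices alone. The one for small windows shows that spectral measures are almost one-dimensional, and the one for large windows shows that an almost one-dimensional spectral measure is absolutely continuous. The multiplicity is computed with random observables. In Section \ref{sec:relations} we comment on the map of \cite{bdi}.

The facts on lattices which we need are collected in Section \ref{sec:facts}. Two proofs are postponed to the appendices.

\section{Preliminaries from the geometry of numbers}\label{sec:facts}

We write $\T=\R/\Z$ and $e(\theta)=e^{2\pi i\theta}$. The distance from $\theta$ to $\Z$ is $\|\theta\|$, and $B(\theta,r)$ is the open arc of centre $\theta$ and radius $r$. Lebesgue measure is denoted by $|\cdot|$, and $\avg$ stands for a normalised sum or integral. The letter $p$ always denotes a prime, and $c$ denotes a small positive absolute constant which may change from line to line. Implied constants are absolute unless we say otherwise.

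\subsection{Points of a random lattice}

Let $X$ be the space of unimodular lattices in $\R^2$, with its $SL(2,\R)$-invariant probability measure $\mu$. The horocycle flow is the action of $h_t(x,y)=(x,y-tx)$. Let $\Lambda^*$ be the set of primitive vectors of $\Lambda\in X$, and let $\rho:=6/\pi^2$. For every bounded Borel set $S\subset\R^2$ we have
\begin{equation}\label{moments}
\E_\mu\,\#(\Lambda^*\cap S)=\rho|S|,\qquad \operatorname{Var}_\mu\#(\Lambda^*\cap S)\ll1+|S| .
\end{equation}
The first formula is Siegel's (\cite{siegel}). It implies that $S$ contains on average $|S|/p^2$ non-zero points of $p\Lambda$. The second is proved in \cite[Section 4.2]{ath-marg} for large $|S|$, and follows for small sets by enlarging them. We shall often combine \eqref{moments} with the inequalities of Markov and Chebyshev without further comment.

For a bounded convex set $S$ of positive area let
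\[
D(S):=\sup\{t>0\,:\,tw\in S-S\ \text{for some}\ w\in\Lambda\setminus\{0\}\}.
\]

\begin{lem}\label{lem:count}
We have $\mu(D(S)>T)\ll|S|/T^2$. For every integer $d\ge1$, any translate of $d\Lambda$ has
\[
|S|/d^2+O(1+D(S)/d)
\]
points in $S$, and it has at most one if $d>D(S)$.
\end{lem}

\begin{proof}
The first claim is Siegel's formula for $(S-S)/T$, and the last is immediate. For the second we may take $d=1$ by scaling. After a unimodular linear map, $S$ lies between two discs with radii comparable to $r=|S|^{1/2}$. If $\ell$ is the length of a shortest vector of $\Lambda$, then $D(S)\asymp r/\ell$, and $\Lambda$ has a fundamental parallelogram of diameter $O(1/\ell)$. If $1/\ell\le r$, the parallelograms which meet $\partial S$ have total area $O(r/\ell)$. If $1/\ell>r$, then $S$ meets $O(1)$ lattice lines parallel to the shortest vector, so both the number of points and $|S|$ are $O(1+r/\ell)$.
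\end{proof}

\subsection{The Poincar\'e map}

Suppose that $\Lambda$ has a vector in the strip $\{0<x\le1\}$, and list its primitive vectors in this strip by increasing slope. By \cite[Theorem 1.1]{ath-che} the list is infinite in both directions. The abscissae of two consecutive vectors form a point $(a,b)\in\Omega$, their slopes differ by $1/(ab)\ge1$, and a step along the list replaces $(a,b)$ by $V(a,b)$.

Let $Y\subset X$ be the set of lattices for which one of the slopes lies in $[0,1)$. For $\Lambda\in Y$ we denote the vectors of the list by $w_k$ and their slopes by $t_k$, with $t_0\in[0,1)$. Then
\[
w_0=(a,\,at_0),\qquad w_1=(b,\,bt_0+1/a),\qquad \omega:=(a,b)\in\Omega .
\]
The map $\Lambda\mapsto(\omega,t_0)$ identifies $Y$ with $\Omega\times[0,1)$. The probability measure $\PP:=\lambda\times dt_0$ equals $(\pi^2/3)\,\mu|_Y$, so upper bounds for $\mu$ are also upper bounds for $\PP$. For instance, \eqref{moments} for the triangles
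\[
\Delta_T:=\{0<x\le1,\ 0\le y<Tx\}
\]
gives
\begin{equation}\label{slopes}
\PP\big(|t_k-\pi^2k/3|>r\big)\ll(k+r)/r^2\qquad(k,r\ge1).
\end{equation}

We regard $L^2(\Omega)$ as a subspace of $L^2(Y,\PP)$ and set $UF(\omega,t_0):=F(V\omega,t_0)$. The \emph{spectral measure} $\sigma_f$ of $f\in L^2(\Omega)$ is defined by $\langle U^kf,f\rangle=\int_\T e(k\theta)\,d\sigma_f$. For a trigonometric polynomial $R(\theta)=\sum\hat R(k)e(k\theta)$ we write $R(U)=\sum\hat R(k)U^k$. For $\beta\ge1$ let $\LLL_\beta$ be the set of $\beta$-Lipschitz functions $f:\Omega\to\mathbb C$ with $|f|\le1$.

The following effective ergodic theorem is proved in Appendix \ref{app:ergodic}.

\begin{lem}\label{lem:ergodic}
Let $f,g\in\LLL_\beta$, $j\ge0$ and $\varphi=(f\circ V^j)\,g$. Then for all $m\ge1$
\[
\Big\|\avg_{0\le k<m}U^k\varphi-\int\varphi\,d\lambda\Big\|_2^2\ll\beta\,(j+1)\,m^{-c}.
\]
In particular $\sigma_f(B(0,r))\ll\beta r^c$ if $f$ has zero mean.
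\end{lem}

\section{Displacements of the initial point}\label{sec:moving}

In this section and in the next one, $n$ and $L$ are large integers with
\[
N:=20n,\qquad L\le N^{1/8}.
\]
We look at the boundary $x=1$ of the strip in the coordinates
\[
(s,z):=\big(y/N,\ (x-1)N/L\big).
\]
Let $\Pi$ be the set $\Lambda^*$ written in these coordinates, and call $\WWW:=(0,1]\times(0,2]$ the \emph{window}. Since $dx\,dy=L\,ds\,dz$, the set $\Pi$ has mean density $\rho L$. For $u,v\in[0,1]$ let
\[
K(u,v;s):=\#\{(s',z)\in\Pi\,:\,0<s'\le s,\ 0<z\le u+vs'\}.
\]

The line $z=u+vs$ has equation $\xi=1$, where
\[
\xi(x,y):=\frac{x-vLy/N^2}{1+uL/N}.
\]
For $\Lambda=(\omega,t_0)\in Y$ we set
\[
\omega':=(\xi(w_0),\xi(w_1)),\qquad T_{u,v}(\omega,t_0):=(\omega',t_0).
\]
We have $\omega'=(\tau a,\tau b-\tau'/a)$, where $\tau=1+O(L/N)$ and $\tau'$ do not depend on $\omega$. Hence $T_{u,v}$ is injective and has Jacobian $1+O(L/N)$.

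Let us describe the orbit of $\omega'$. The form $\xi$ is positive on the cone $\{x>0,\ 0\le y\le0.9Nx\}$. The primitive vectors of this cone with $\xi\le1$ are the $w_k$ which lie in it, together with some \emph{extra vectors}, for which $0<z\le u+vs$. Almost surely the extra vectors belong to $\WWW$, and an extra vector of slope $t$ has $s=t/N+O(L/N)$. Now $\xi$ is the first row of a matrix of $SL(2,\R)$, and this matrix preserves the counterclockwise order. Applying the description of $V$ to the image of $\Lambda$, we obtain the following rule. Suppose that $w_0,\dots,w_{j+1}$ lie in the cone, and that there is no extra vector between $w_0$ and $w_1$, nor between $w_j$ and $w_{j+1}$. Then $\omega'\in\Omega$ and
\begin{equation}\label{rule}
V^{j+K}\omega'=(\xi(w_j),\xi(w_{j+1}))=V^j\omega+O(L/N),
\end{equation}
where $K$ is the number of extra vectors between $w_0$ and $w_j$.

We shall average over the displacements after discarding a few of them.

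\begin{defn}
A \emph{cut-off} is a measurable function $\chi:X\times[0,1]^2\to\{0,1\}$, and $\loss(\chi)$ is the measure of $\{\chi=0\}$ with respect to $\mu\times du\,dv$. Given $\chi$, for $F\in L^2(Y)$ extended by zero we set
\[
\AAA F(\Lambda):=\iint\chi(\Lambda,u,v)\,F(T_{u,v}\Lambda)\,du\,dv .
\]
For $s\in[1/8,7/8]$ we also set
\[
G(s,\theta)=\sum_{j\ge0}G_j(s)\,e(j\theta):=\iint\chi(\Lambda,u,v)\,e\big(\theta K(u,v;s)\big)\,du\,dv,
\]
\[
\Gamma(s,\theta):=\E_\mu|G(s,\theta)|^2,\qquad\bar\Gamma(\theta):=\int_{1/8}^{7/8}\Gamma(s,\theta)\,ds .
\]
\end{defn}

Note that $G_j\ge0$ and $\sum_jG_j\le1$. The next two lemmas say that $\AAA$ has almost no effect on the iterates well before time $n/L$, and that it acts on the iterates around time $n$ as a convolution with $(G_j)$.

\begin{lem}\label{lem:early}
Let $\sqrt n/2\le m\le n$ and $g\in\LLL_\beta$. For all $F\in L^2(Y)$ and $0\le i<m$
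\[
|\langle F-\AAA F,U^ig\rangle|\ll\|F\|_2\Big(\big(\loss(\chi)+Lm/n\big)^{1/2}+\beta L/n\Big).
\]
\end{lem}

\begin{proof}
Let $Y_{u,v}$ be the set of $\Lambda\in Y$ such that $\chi(\Lambda,u,v)=1$, $t_m\le10m$, and no point of $\Pi\cap\WWW$ has $s\le20m/N$. By \eqref{moments} and \eqref{slopes}, the average over $(u,v)$ of $\PP(Y\setminus Y_{u,v})$ is $O(\loss(\chi)+Lm/n)$.

Consider $\int\chi\,(F\circ T_{u,v})\,\overline{U^ig}\,d\PP$. The complement of $Y_{u,v}$ contributes $O(\|F\|_2\,\PP(Y\setminus Y_{u,v})^{1/2})$. On $Y_{u,v}$, rule \eqref{rule} allows us to replace $U^ig$ by $(U^ig)\circ T_{u,v}$ with an error $O(\beta L/n)$. A change of variables then gives the integral of $F\,\overline{U^ig}$ over $T_{u,v}Y_{u,v}$, up to $O(\|F\|_2L/n)$. The complement of this set in $Y$ has measure at most $\PP(Y\setminus Y_{u,v})+O(L/n)$. It remains to use the Cauchy-Schwarz inequality and to average over $(u,v)$.
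\end{proof}

We say that $s$ is \emph{attached} to an integer $k_0\in[n,5n]$ if $k_0\le3Ns/\pi^2\le k_0+1$. In this case $0.16<s<0.83$.

\begin{lem}\label{lem:late}
Let $s$ be attached to $k_0$. Outside a subset of $Y$ of measure $O(LN^{-1/4})$, for all $(u,v)$ and all $k$ with $|k-k_0|\le2\sqrt n$, we have $\omega'\in\Omega$ and
\[
V^k\omega'=V^{k-K(u,v;s)}\omega+O(L/N).
\]
\end{lem}

\begin{proof}
By \eqref{slopes} we may assume that $t_1\le\sqrt N$, and that $|t_j-sN|\le N^{3/4}$ for $|j-k_0|\le4\sqrt n$. Here only the two extreme values of $j$ have to be checked. By \eqref{moments} we may assume that $\#(\Pi\cap\WWW)\le\sqrt n$, and that no point of $\Pi\cap\WWW$ has first coordinate within $2N^{-1/4}$ of $0$ or of $s$. Then \eqref{rule} holds with $K=K(u,v;s)$ whenever $|j-k_0|\le3\sqrt n$, and we take $j=k-K$.
\end{proof}

\begin{prop}\label{prop:reduction}
There exists $c_1\in(0,1/100)$ with the following property. Let $L,\beta\le n^{c_1}$ and $f\in\LLL_\beta$, and let $R$ be a trigonometric polynomial of degree at most $L^2$ with $|R|\le1$. If $s$ is attached to $k_0$, then
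\begin{equation}\label{red-local}
\avg_{|k-k_0|\le\sqrt n}\|\AAA U^kR(U)f\|_2^2\ll\int_\T\Gamma(s,\theta)\,|R(\theta)|^2\,d\sigma_f+L^{-2}.
\end{equation}
Consequently
\begin{equation}\label{red-global}
\frac1n\sum_{k=n}^{5n}\|\AAA U^kR(U)f\|_2^2\ll\int_\T\bar\Gamma\,|R|^2\,d\sigma_f+L^{-2}.
\end{equation}
\end{prop}

\begin{proof}
Let $F=R(U)f$. We have $\sum|\hat R(k)|\le2L$, so $|F|\le2L$. Let $c_2$ be a small constant with $2c_1<c_2$. We discard the exceptional set of Lemma \ref{lem:late} and the set where $\#(\Pi\cap\WWW)>n^{c_2}$, at a cost $O(L^3n^{-c_2})$. On the remaining set
\[
\AAA U^kF(\Lambda)=\sum_{0\le j\le n^{c_2}}G_j(s)\,F(V^{k-j}\omega)+O(\beta L^2/n).
\]
We expand the squared modulus of the sum and average over $k$. The result is a linear combination of the quantities
\[
\avg_{|k-k_0|\le\sqrt n}f(V^{k+i}\omega)\,\overline{f(V^{k+i'}\omega)},\qquad|i|,|i'|\le2n^{c_2},
\]
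with coefficients of total modulus at most $4L^2$. If each quantity is replaced by its mean $\langle U^if,U^{i'}f\rangle$, the combination becomes $\int|G(s,\theta)|^2|R(\theta)|^2d\sigma_f$. By Lemma \ref{lem:ergodic}, the expected sum of the deviations from the means is $O(n^{2c_2}(\beta n^{c_2-c})^{1/2})$. We choose first $c_2$ and then $c_1$ so small that all the errors are $O(L^{-2})$. This proves \eqref{red-local}. Averaging over $k_0$ and over the attached values of $s$ gives \eqref{red-global}.
\end{proof}

\section{The distribution of the shift}\label{sec:shift}

Let $S\subset\R^2$ be a rectangle with sides parallel to the axes. We identify it with $(0,1]^2$ by rescaling its sides, and let $\kappa(s,z)$ be the number of points of $\Lambda^*$ in $(0,s]\times(0,z]$. Set
\[
\Theta_S(\theta):=\sup_{|\varphi|,|\psi|\le1}\Big|\int_0^1\!\!\int_0^1\varphi(s)\,\psi(z)\,e(\theta\kappa(s,z))\,ds\,dz\Big| .
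\]
The following bilinear estimate is proved in Appendix \ref{app:bilinear}.

\begin{prop}\label{prop:bilinear}
There exists $\eta_0\in(0,1]$ such that for all $S$ and all $\vartheta\in(0,1/2]$
\[
\E_\mu\sup_{\|\theta\|\ge\vartheta}\Theta_S(\theta)\ll(\vartheta|S|)^{-\eta_0}.
\]
\end{prop}

From now on $\eta:=\eta_0/32$. In this section we also set
\[
\varepsilon:=1/\lceil L^{7/8}\rceil,\qquad M:=\varepsilon L\asymp L^{1/8}.
\]
For an interval $I=(s_I,s_I+\varepsilon]$ let $\kappa_I(s,z):=\#(\Pi\cap(s_I,s]\times(0,z])$. Let $\Theta_I$ be the function $\Theta_S$ for the rectangle which in the coordinates $(s,z)$ is $I\times(0,2]$. Its area in the original coordinates is $2M$, hence
\begin{equation}\label{bilinear}
\E_\mu\sup_{\|\theta\|\ge L^{-1/16}}\Theta_I(\theta)\ll L^{-2\eta},\qquad\E_\mu\sup_\theta\,\sin^2(\pi\theta)\,\Theta_I(\theta)\ll L^{-2\eta}.
\end{equation}

We also need to know that the law of $\Pi$ near the window is almost invariant under translations. For $\tau\in\R^2$ let $K^\tau$ be defined as $K$ with $\Pi-\tau$ in place of $\Pi$, and let $G^\tau(s,\theta):=\iint e(\theta K^\tau(u,v;s))\,du\,dv$.

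\begin{lem}\label{lem:translation}
For every $\tau\in[-\sqrt N,\sqrt N]^2$ there exists $g\in SL(2,\R)$ such that, for all $s$ and $\theta$,
\[
\E_\mu\big|G^0(s,\theta)(g^{-1}\Lambda)-G^\tau(s,\theta)(\Lambda)\big|\ll L^{-2}.
\]
Moreover the values of $D(\WWW)$ for $\Lambda$ and for $g^{-1}\Lambda$ differ at most by a factor $2$.
\end{lem}

\begin{proof}
Let $\tau=(\tau_1,\tau_2)$ and $r=1+\tau_2L/N$, and take $g(x,y)=(rx,\ \tau_1Nx+y/r)$. In the new coordinates
\[
g(s,z)=(s/r+\tau_1Lz/N,\ rz)+\tau ,
\]
and the linear part is the identity up to $O(L/\sqrt N)$. This gives the last claim. Moreover, for a convex set $S\subset\WWW$, the symmetric difference of $gS$ and $S+\tau$ meets $\Pi$ with probability $O(L^2/\sqrt N)=O(L^{-2})$. We apply this to the region under each line and integrate over $(u,v)$.
\end{proof}

\subsection{A power saving}

\begin{prop}\label{prop:power}
Let $\chi=1$. Then $\Gamma(s,\theta)\ll L^{-\eta}$ for all $s\in[1/8,7/8]$ and $\|\theta\|\ge L^{-1/16}$.
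\end{prop}

\begin{proof}
By Lemma \ref{lem:translation} and the invariance of $\mu$, it is enough to bound $\E_\mu\avg_{0<t\le\varepsilon}|G^{(t,0)}(s,\theta)|$. The change of variable $u\mapsto u-vt$ gives
\[
G^{(t,0)}(s,\theta)=\iint e\big(\theta K(u,v;s+t)-\theta K(u,v;t)\big)\,du\,dv+O(\varepsilon).
\]
Let $I=(s,s+\varepsilon]$. For each $(u,v)$, the squares $(0,\varepsilon]\times(u,u+\varepsilon]$ and $I\times(u+vs,u+vs+\varepsilon]$ are disjoint from $\Pi$ except with probability $O(L\varepsilon^2)$. When they are,
\[
K(u,v;t)=K(u,0;t),\qquad K(u,v;s+t)=K(u,v;s)+\kappa_I(s+t,u+vs).
\]
The first of these does not depend on $v$. Up to $O(L^{-3/4})$ we are left with the expectation of
\[
\int_0^1\avg_{0<t\le\varepsilon}\Big|\int_0^1e(\theta K(u,v;s))\,e(\theta\kappa_I(s+t,u+vs))\,dv\Big|\,du .
\]
With the variable $z=u+vs$ in place of $v$, this is at most $16\,\Theta_I(\theta)$. We conclude by \eqref{bilinear}.
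\end{proof}

\subsection{Large windows}

For fixed $v$ the function $u\mapsto K(u,v;s)$ takes about $L$ values, so Parseval's identity suggests $\int\bar\Gamma\approx1/L$. We now gain a power of $L$ from the average over $v$.

\begin{prop}\label{prop:large}
There is a cut-off with $\loss(\chi)\ll L^{-\eta}$ such that $G(s,\cdot)$ always has degree at most $2L$ and
\[
\int_\T\sin^2(\pi\theta)\,\bar\Gamma(\theta)\,d\theta\ll L^{-1-\eta}.
\]
\end{prop}

\begin{proof}
Let $\chi(\Lambda,u,v)=1$ if and only if $\#(\Pi\cap\WWW)\le2L$ and the level set of the monotone function $K(\cdot,v;1/8)$ which contains $u$ has length at most $L^{\eta-1}$. If the second condition fails, one of the two parallelograms
\[
\{0<s\le1/8,\ \ 0<\pm(z-u-vs)<L^{\eta-1}/2\}
\]
is disjoint from $\Pi$. Hence $\loss(\chi)\ll L^{-\eta}$ by \eqref{moments}. For $s\ge1/8$ each level set of $K(\cdot,v;s)$ is contained in a level set of $K(\cdot,v;1/8)$. By Parseval's identity, for every measurable $E\subset[0,1]$,
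\begin{equation}\label{parseval}
\int_\T\Big|\int_E\chi\,e(\theta K(u,v;s))\,du\Big|^2d\theta\le|E|\,L^{\eta-1}.
\end{equation}

It is enough to bound the expectation of $\avg_{s\in I}\int\sin^2(\pi\theta)|G(s,\theta)|^2d\theta$ for each interval $I=(s_I,s_I+\varepsilon]\subset[1/8,7/8]$. We divide the range of $u$ into intervals $J=[u_J,u_J+\varepsilon)$ and set
\[
z_{J,v}:=u_J+vs_I,\qquad k_{J,v}:=K(u_J,v;s_I),\qquad g_{J,v}(\theta):=\int_J\chi\,e(\theta K(u,v;s_I))\,du .
\]
Call the pair $(J,v)$ \emph{typical} if
\begin{enumerate}
\item[(a)] $I\times(0,2]$ contains at most $2M$ points of $\Pi$;
\item[(b)] $I\times[z_{J,v},z_{J,v}+2\varepsilon]$ contains no point of $\Pi$;
\item[(c)] $M/20\le K(u_J+\varepsilon,v;s_I)-k_{J,v}\le M$;
\item[(d)] $|k_{J,v}-\rho Ls_I(u_J+vs_I/2)|\le L^{3/4}$.
\end{enumerate}
The count in (c) has mean $\rho Ms_I\in[0.07M,0.54M]$. By \eqref{moments} a given pair fails to be typical with probability $O(1/M)$. By \eqref{parseval}, the part of $G(s,\cdot)$ which comes from the other pairs has squared $L^2$ norm of expectation $O(L^{\eta-1}/M)=O(L^{-1-\eta})$.

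In the rest of the proof all sums are restricted to typical pairs. By (b), their contribution to $G(s,\theta)$ for $s\in I$ is
\[
G'(s,\theta)=\int_0^1\sum_Jg_{J,v}(\theta)\,e(\theta\kappa_I(s,z_{J,v}))\,dv .
\]
Setting $\Xi(\theta;z,z'):=\avg_{s\in I}e(\theta\kappa_I(s,z)-\theta\kappa_I(s,z'))$, we obtain
\begin{equation}\label{expansion}
\avg_{s\in I}\int_\T\sin^2(\pi\theta)\,|G'|^2\,d\theta=\iint\sum_{J,J'}\int_\T\sin^2(\pi\theta)\,g_{J,v}\,\overline{g_{J',v'}}\ \Xi(\theta;z_{J,v},z_{J',v'})\,d\theta\,dv\,dv' .
\end{equation}
The frequencies of $g_{J,v}$ lie in $[k_{J,v},k_{J,v}+M]$ by (c), and those of $\Xi$ lie in $[-2M,2M]$ by (a). So the integral in $\theta$ vanishes unless $|k_{J,v}-k_{J',v'}|\le4M$. In this case we write $(J,v)\sim(J',v')$.

Fix $(J,v)$ and $\theta$. By the lower bound in (c), for each $v'$ there are $O(1)$ intervals $J'$ with $(J',v')\sim(J,v)$. By (d) they satisfy
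\[
z_{J',v'}=z_{J,v}+(v'-v)\,s_I/2+O(L^{-1/4}).
\]
The function $\Xi(\theta;z_{J,v},\cdot)$ is a step function on $[0,2]$ with at most $2M$ jumps. Hence the error $O(L^{-1/4})$ matters only for a set of $v'$ of measure $O(ML^{-1/4})=O(1/M)$. Therefore
\[
\int_0^1\sum_{J':\,(J',v')\sim(J,v)}|\Xi(\theta;z_{J,v},z_{J',v'})|\,dv'\ll\int_0^2|\Xi(\theta;z_{J,v},z')|\,dz'+\frac1M\ll\Theta_I(\theta)+\frac1M .
\]
We now use $2|g_{J,v}\,g_{J',v'}|\le|g_{J,v}|^2+|g_{J',v'}|^2$ and the symmetry of the relation $\sim$. It follows that \eqref{expansion} is at most a constant times
\[
\Big(\sup_\theta\,\sin^2(\pi\theta)\,\Theta_I(\theta)+\frac1M\Big)\int_0^1\sum_J\int_\T|g_{J,v}|^2\,d\theta\,dv .
\]
The second factor is at most $L^{\eta-1}$ by \eqref{parseval}, and the first has expectation $O(L^{-2\eta})$ by \eqref{bilinear}.
\end{proof}

\subsection{Small windows}

For small $L$ we obtain the same gain at each frequency. We use the well-known local model for primitive points, in which a random coset of $p\Lambda$ is removed for each prime $p$ (see \cite{martineau}).

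\begin{prop}\label{prop:small}
If $L\le(\log N)^{1/4}$, there is a cut-off with $\loss(\chi)\ll L^{-\eta}$ such that for all $\theta$
\[
\sin^{200}(\pi\theta)\,\bar\Gamma(\theta)\ll L^{-1-\eta}.
\]
\end{prop}

\begin{proof}
Let $\chi$ be the indicator of $\{D(\WWW)\le L^{3/4}\}$. Then $\loss(\chi)\ll L^{-1/2}$ by Lemma \ref{lem:count}. We shall prove that
\begin{equation}\label{small-bound}
\Gamma(s,\theta)\ll L^{-9/8}+|\cos\pi\theta|^{L^{1/50}}.
\end{equation}
This suffices, because the last term multiplied by $\sin^{200}(\pi\theta)$ is $O(L^{-2})$. By Lemma \ref{lem:translation} it is enough to fix a lattice with $D(\WWW)\le2L^{3/4}$, and to prove the bound \eqref{small-bound} for the mean of $|G^\tau(s,\theta)|^2$ over $\tau\in[-\sqrt N,\sqrt N]^2$.

\smallskip\noindent\emph{The random sieve.}
Replace $\Lambda^*$ by the set of points of $\Lambda$ which lie in no $p\Lambda$ with $p\le L^3$. For each $\tau$ this changes $G^\tau$ on a set of lattices of measure $O(L\sum_{p>L^3}p^{-2})=O(L^{-2})$, which is harmless. The new set is periodic under $Q\Lambda$, where $Q=\prod_{p\le L^3}p\le4^{L^3}$.

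In the coordinates $(s,z)$ the lattice has covolume $1/L$, and its shortest vector has length comparable to $1/D(\WWW)$. So it has a fundamental parallelogram of diameter $O(D(\WWW)/L)=O(1)$. Up to an error $O(Q/\sqrt N)=O(L^{-2})$ we may therefore take $\tau$ uniform modulo $Q\Lambda$. We condition on $\tau$ modulo $\Lambda$. By the Chinese remainder theorem, the points counted by $K^\tau$ are then obtained from a fixed translate of $\Lambda$ by removing, independently for each $p\le L^3$, a uniformly chosen coset of $p\Lambda$.

We have $|G^\tau|^2=\int e(\theta Z)\,du\,dv\,du'\,dv'$, where $Z=K^\tau(u,v;s)-K^\tau(u',v';s)$. The variable $Z$ counts, with signs $\pm1$, the remaining points in the region between the two lines over $(0,s]$. This region is the union of at most two convex sets. Its area in the original coordinates is
\[
A\asymp dL,\qquad d:=|u-u'|+|v-v'|,
\]
and its convex hull $S$ has area $O(A)$.

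\smallskip\noindent\emph{Degenerate pairs of lines.}
Let $D_0:=AL^{-1/24}$. Call the pair of lines \emph{degenerate} if $d<L^{-3/5}$ or $D(S)>D_0$. Since $D(S)\le2L^{3/4}$, the second case requires $d\ll L^{-1/4+1/24}$. For a given pair, it occurs on a set of lattices of measure $O(L^{1/12}/A)$, by Lemma \ref{lem:count}. After integration over the lattice, the degenerate pairs contribute at most a constant times
\[
L^{-6/5}+\int_0^{O(L^{-1/4+1/24})}\frac{L^{1/12}}{rL}\,r\,dr\ll L^{-9/8}.
\]

\smallskip\noindent\emph{The other pairs.}
Fix a non-degenerate pair, so that $A\gg L^{2/5}$, and condition on the cosets chosen for $p\le D_0$. Let $A'$ be the number of points of the region which survive these primes. Since $\sum_pp^{-2}<0.46$, Lemma \ref{lem:count} gives
\[
2A\ge A'\ge0.54\,A-O(D_0\log L)\ge A/2 .
\]
A prime $p>D_0$ removes at most one of these points, and it removes each given one with probability $p^{-2}$. We realise this in two stages. With probability $2A'/p^2$, which is less than $1$, the prime \emph{selects} a uniformly chosen survivor. A fair coin then decides whether the selected point is removed.

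The number of selections is a sum of independent Bernoulli variables, with mean comparable to
\[
A/(D_0\log D_0)\asymp L^{1/24}/\log L .
\]
By Chernoff's bound it lies between $L^{1/48}$ and $L^{1/24}$ except with probability $O(L^{-3})$. Given such a number, the probability that at least ten selections repeat an earlier one is at most $(L^{1/12}/A')^{10}\ll L^{-3}$. Otherwise at least $L^{1/50}$ points are selected exactly once. Conditionally on the selections, the coins of these points change $Z$ by $\pm1$, independently of each other and of the remaining coins. Hence $|\E\,e(\theta Z)|\le|\cos\pi\theta|^{L^{1/50}}+O(L^{-3})$, and \eqref{small-bound} follows.
\end{proof}

\section{Decay of correlations}\label{sec:decay}

We can now prove the first of our two results. The norm $\|f\|_{\rm Lip}$ is the sum of the supremum norm and of the Lipschitz constant.

\begin{thm}\label{thm:decay}
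There exist $C,\delta>0$ such that for all Lipschitz functions $f,g$ on $\Omega$ and all $n\ge1$
\[
\Big|\int_\Omega(f\circ V^n)\,g\,d\lambda-\int_\Omega f\,d\lambda\int_\Omega g\,d\lambda\Big|\le C\,\|f\|_{\rm Lip}\,\|g\|_{\rm Lip}\,n^{-\delta}.
\]
\end{thm}

\begin{proof}
We may assume that $f,g\in\LLL_1$, that $f$ has zero mean and that $n$ is large. Take $L=\lfloor n^{c_1}\rfloor$, $m=\lfloor\sqrt n\rfloor$ and $\chi=1$. Since $\langle U^nf,g\rangle=\langle U^{n+i}f,U^ig\rangle$, Lemma \ref{lem:early} gives
\[
|\langle U^nf,g\rangle|\le\avg_{0\le i<m}\|\AAA U^{n+i}f\|_2+O(L^{1/2}n^{-1/4}).
\]
We apply \eqref{red-local} with $k_0=n$ and $R=1$, and then Proposition \ref{prop:power}. The square of the average is $O(L^{-\eta}+\sigma_f(B(0,L^{-1/16})))$, and this is $O(L^{-c})$ by Lemma \ref{lem:ergodic}.
\end{proof}

\begin{rem}
Let $\gamma_i$ be the Farey fractions of order $Q$, and let $E_x:=\{(a,b)\in\Omega:ab\ge1/x\}$. Consider the proportion of indices $i$ for which
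\[
Q^2(\gamma_{i+1}-\gamma_i)\le x\qquad\text{and}\qquad Q^2(\gamma_{i+n+1}-\gamma_{i+n})\le y .
\]
By the equidistribution of the periodic orbits of $V$ (\cite{ath-che}), it tends to $\lambda(E_x\cap V^{-n}E_y)$ as $Q\to\infty$. The sets $E_x$ are convex, so their indicators can be approximated by Lipschitz functions uniformly in $x$. Theorem \ref{thm:decay} then shows that the limit is $\lambda(E_x)\lambda(E_y)+O(n^{-c})$. Thus Farey gaps which are $n$ places apart become independent at a polynomial rate.
\end{rem}

\section{The spectrum}\label{sec:spectrum}

Fix a smooth even function $\phi:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Set
\[
\Phi_n(\theta):=\sum_k\phi(k/n)\,e(k\theta),\qquad\Psi_n(\theta):=\sum_{k>0}\big(\phi(k/2n)-\phi(k/n)\big)\,e(-k\theta).
\]
Then $\Phi_{2n}-\Phi_n=2\operatorname{Re}\Psi_n$, and both kernels are $O(n(1+n\|\theta\|)^{-3})$. In particular, for a measure $\sigma$ of mass at most $1$ and a smooth function $R$,
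\begin{equation}\label{commutator}
\|\Psi_n*(R\sigma)-R\cdot(\Psi_n*\sigma)\|_1\ll\|R'\|_\infty/n .
\end{equation}
In this section $n$ always denotes a power of $2$. The following inequality explains why $1/L$ is the critical size for $\bar\Gamma$.

\begin{lem}\label{lem:criterion}
Let $L\le N^{1/8}$ and $\loss(\chi)\ll L^{-\eta}$. For $f\in\LLL_\beta$ and a trigonometric polynomial $R$ with $|R|\le1$ we have
\[
\|\Psi_n*(R\sigma_f)\|_1\ll L^{-\eta/4}+\frac{\beta L}n+\Big(\frac{L^{1+\eta/2}}n\sum_{k=n}^{5n}\|\AAA U^kR(U)f\|_2^2\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\zeta$ be a measurable function on $\T$ with $|\zeta|\le1$, and let $H(\theta'):=\int\zeta(\theta)\Psi_n(\theta-\theta')\,d\theta$. Then $\|H\|_\infty\ll1$ and the frequencies of $H$ lie in $[n,4n]$. With $F=R(U)f$ and $m=\lfloor nL^{-1-\eta/2}\rfloor$ we have
\[
\int_\T\zeta\cdot\big(\Psi_n*(R\sigma_f)\big)\,d\theta=\langle H(U)F,f\rangle=\frac1m\sum_{0\le i<m}\langle U^iH(U)F,U^if\rangle .
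\]
Since $\|H(U)F\|_2\ll1$, Lemma \ref{lem:early} allows us to insert $\AAA$ with an error $O(L^{-\eta/4}+\beta L/n)$. We are left with
\[
\frac1m\sum_{0\le i<m}\Big\langle\sum_{k=n}^{5n}\hat H(k-i)\,\AAA U^kF,\ U^if\Big\rangle .
\]
The matrix $(\hat H(k-i))$ acts with norm $\|H\|_\infty$ on square summable sequences with values in a Hilbert space. Hence the last expression is at most $m^{-1/2}\|H\|_\infty(\sum_{k=n}^{5n}\|\AAA U^kF\|_2^2)^{1/2}$ in modulus.
\end{proof}

\subsection{Absolute continuity}

We first use the small windows to show that a spectral measure rarely gives much more than mass $1/L$ to an arc of length $1/L$.

\begin{prop}\label{prop:dimension}
Let $f\in\LLL_1$ and $d\nu:=\sin^{100}(\pi\theta)\,d\sigma_f$. The open sets
\[
Z_L:=\{\theta\in\T\,:\,\nu(B(\theta,5/L))>L^{-1+\eta/9}\}
\]
satisfy $\nu(Z_L)\ll_f(\log L)^{-c}$.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:criterion}, \eqref{red-global} and Proposition \ref{prop:small} with $R=\sin^{100}(\pi\theta)$ and with windows of size $\lfloor(\log N)^{1/4}\rfloor$. This gives
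\begin{equation}\label{weak-blocks}
\|\Psi_n*\nu\|_1\ll(\log2n)^{-c}.
\end{equation}
We may assume that $\nu\ne0$. Let $P(\theta,y):=\sum_k\hat\nu(k)e^{-2\pi|k|y}e(k\theta)$ be its Poisson integral, a positive harmonic function on $\{y>0\}$. On functions with frequencies in $n\le|k|\le4n$, the multipliers $ke^{-2\pi|k|y}$ and $|k|e^{-2\pi|k|y}$ act on $L^1$ with norm $O(n(1+ny)^{-2})$. Summing \eqref{weak-blocks} over the powers of $2$ we get
\[
\int_\T|\nabla P(\theta,y)|\,d\theta\ll y^{-1}(\log1/y)^{-c}\qquad(0<y\le1/2).
\]
Consider the entropy $\EEE(y):=\int_\T P\log P\,d\theta$. The Laplacian of $P\log P$ is $|\nabla P|^2/P$, and $|\nabla P|\le P/y$ by Harnack's inequality. Hence
\[
\EEE''(y)=\int_\T\frac{|\nabla P|^2}P\,d\theta\ll y^{-2}(\log1/y)^{-c}.
\]
Two integrations give $\EEE(1/L)\ll_f(\log L)^{1-c}$. On the set $Z_L':=Z_L+B(0,1/L)$ we have $P(\theta,1/L)\gg L^{\eta/9}$. Since $P\log P\ge-1$ everywhere, for large $L$ we obtain
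\[
\nu(Z_L)\ll\int_{Z_L'}P(\theta,1/L)\,d\theta\ll\frac{\EEE(1/L)+1}{\log L}\ll_f(\log L)^{-c}.\qedhere
\]
\end{proof}

The bound \eqref{weak-blocks} is not summable over the powers of $2$. The large windows give a summable bound, but only on the set
\[
\GGG_L(f):=\big\{\theta\in\T\,:\,\|\theta\|\ge L^{-\eta/16},\ \ \sigma_f(B(\theta,4/L))\le L^{-1+\eta/8}\big\}.
\]

\begin{prop}\label{prop:blocks}
If $L,\beta\le n^{c_1}$ and $f\in\LLL_\beta$, then
\[
\int_{\GGG_L(f)}|\Psi_n*\sigma_f|\,d\theta\ll L^{-\eta/8}.
\]
\end{prop}

\begin{proof}
We may assume that $L$ is large. Let $R$ be the convolution of the indicator of $\GGG_L(f)+B(0,1/L)$ with the Fej\'er kernel of degree $L^2$. Then $0\le R\le1$, we have $R\ge1/2$ on $\GGG_L(f)$, and $R\ll1/L$ outside $\GGG':=\GGG_L(f)+B(0,2/L)$.

Divide $\T$ into $L$ equal arcs. Each arc which meets $\GGG'$ has $\sigma_f$-measure at most $L^{-1+\eta/8}$. For a trigonometric polynomial $H$ of degree $O(L)$, the sum of the maxima of $|H|^2$ over the arcs is at most $L\|H\|_2^2+2\|H\|_2\|H'\|_2\ll L\|H\|_2^2$. Therefore
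\[
\int_{\GGG'}|H|^2\,d\sigma_f\ll L^{\eta/8}\,\|H\|_2^2 .
\]
We use the cut-off of Proposition \ref{prop:large} and take $H=(1-e(\theta))\,G(s,\theta)$. Since $\sin^2(\pi\theta)\gg L^{-\eta/8}$ on $\GGG'$, we get
\[
\int_\T\bar\Gamma\,R^2\,d\sigma_f\ll L^{\eta/4}\int_\T\sin^2(\pi\theta)\,\bar\Gamma\,d\theta+L^{-2}\ll L^{-1-3\eta/4}.
\]
Lemma \ref{lem:criterion} and \eqref{red-global} now give $\|\Psi_n*(R\sigma_f)\|_1\ll L^{-\eta/8}$. We conclude by \eqref{commutator}, since $\|R'\|_\infty\ll L^2$.
\end{proof}

\begin{thm}\label{thm:ac}
For every $f\in L^2(\Omega,\lambda)$ with zero mean, $\sigma_f$ is absolutely continuous.
\end{thm}

\begin{proof}
The vectors with absolutely continuous spectral measure form a closed subspace, so we may assume that $f\in\LLL_1$. By Lemma \ref{lem:ergodic} we have $\sigma_f(\{0\})=0$. Suppose that $\sigma_f$ is not absolutely continuous. Then there is a compact set $E\subset\T\setminus\{0\}$ with $|E|=0$ and $\sigma_f(E)>0$.

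Let $L_i:=2^{2^i}$. By Proposition \ref{prop:dimension} we have $\sum_i\nu(Z_{L_i})<\infty$. After removing from $E$ the open sets $Z_{L_i}$ with $i$ large, we may assume that $E$ is disjoint from them. Near $E$ the measures $\nu$ and $\sigma_f$ are comparable. Hence
\[
E+B(0,1/L_i)\subset\GGG_{L_i}(f)\qquad\text{for all large }i.
\]
Let $L(n)$ be the largest $L_i$ not exceeding $n^{c_1}$, so that $L(n)\ge n^{c_1/2}$. Take $n_0<n_1$ large and set $O:=E+B(0,1/L(n_1))$. Then $O\subset\GGG_{L(n)}(f)$ for $n_0\le n\le n_1$. Let $\zeta:\T\to[0,1]$ be an $L(n_1)$-Lipschitz function which equals $1$ on $E$ and vanishes outside $O$. We have $\|\Phi_{n_1}*\zeta-\zeta\|_\infty\ll L(n_1)/n_1$. By Proposition \ref{prop:blocks},
\begin{align*}
\sigma_f(E)&\le\int_O|\Phi_{n_0}*\sigma_f|\,d\theta+2\sum_{n_0\le n<n_1}\int_O|\Psi_n*\sigma_f|\,d\theta+\|\Phi_{n_1}*\zeta-\zeta\|_\infty\\
&\ll n_0\,|O|+n_0^{-c}+L(n_1)/n_1 .
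\end{align*}
As $n_1\to\infty$ we have $|O|\to|E|=0$. Letting then $n_0\to\infty$ we find $\sigma_f(E)=0$, a contradiction.
\end{proof}

\subsection{Multiplicity}

It remains to show that the multiplicity is infinite at almost every frequency. As in \cite{ffk,aft}, we look for many almost orthogonal observables with almost flat spectral densities. Ours will have random signs on a grid of mesh $1/q$, and so we first show that orbits rarely return to the same square of the grid. Set
\[
r_k:=\lambda\{\omega\in\Omega\,:\,|V^k\omega-\omega|_\infty\le1/q\}.
\]

\begin{lem}\label{lem:returns}
We have $\sum_{1\le k\le4q^{5/4}}r_k\ll q^{-1/4}$.
\end{lem}

\begin{proof}
Let $T=q^{3/2}$, and associate to $\omega=(a,b)$ the lattice with $t_0=0$. We discard the $\omega$ for which $a<1/T$, or $t_{k+1}>T$ for some $k\le4q^{5/4}$. By \eqref{slopes} they have measure $O(1/T)$, so they contribute $O(q^{-1/4})$ to the sum.

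For the other $\omega$ write $w_k=iw_0+jw_1$. Then $0\le j\le j/a\le T$ and $|i|\le(1+j)/a\le2T$, and the same holds for $w_{k+1}$. Thus $V^k\omega=\gamma_k\omega$, where the matrices $\gamma_k\in SL(2,\Z)$ are distinct, differ from the identity, and have entries at most $2T$ in modulus. It is therefore enough to sum, over all such matrices $\gamma$, the area of
\[
\{\omega\in[0,1]^2\,:\,|(\gamma-\mathrm{Id})\omega|_\infty\le1/q\}.
\]
This area is $O(q^{-2}/|\tr\gamma-2|)$ if $\tr\gamma\ne2$, and it is $O(q^{-1}/\|\gamma\|)$ if $\tr\gamma=2$. By the divisor bound there are $O(r^{1.1})$ matrices of $SL(2,\Z)$ with a given trace and norm at most $r$. The sum is then $O(q^{-2}T^{1.1}\log T+q^{-1}T^{0.1})=O(q^{-1/4})$.
\end{proof}

Let $q$ be even and divide $(1/2,1]^2\subset\Omega$ into squares $S$ of side $1/q$. Fix a non-zero smooth function $\psi$ with values in $[0,1]$ and compact support in $(0,1)^2$. Let $\psi_S$ be its rescaled copy on $S$. The number $c_\psi:=\sum_S\|\psi_S\|_2^2>0$ does not depend on $q$. Let $\epsilon$ be a complex random variable with zero mean and $|\epsilon|\le1$. With independent copies $\epsilon_S$ of $\epsilon$ we set
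\[
F_q:=\sum_S\epsilon_S\,\psi_S .
\]
Then $F_q\in\LLL_\beta$ with $\beta\ll q$. By Theorem \ref{thm:ac}, the measure $\sigma_{F_q}$ is the sum of an atom at $0$ and of a measure with a density, which we call $\varphi_q$.

\begin{prop}\label{prop:flat}
As $q\to\infty$, the density $\varphi_q$ tends to the constant $c_\psi\,\E|\epsilon|^2$ in measure, jointly in $\theta$ and in the variables $\epsilon_S$.
\end{prop}

\begin{proof}
Write $F=F_q$, and let $n_0$ be the power of $2$ in $[q^{5/4},2q^{5/4})$. For each choice of the $\epsilon_S$ we have, with convergence in measure,
\[
\varphi_q=\Phi_{n_0}*\sigma_F+2\operatorname{Re}\sum_{n\ge n_0}\Psi_n*\sigma_F .
\]
We treat three ranges of frequencies separately.

\smallskip\noindent\emph{Low frequencies.}
We have $\langle U^kF,F\rangle=\sum_{S,S'}\epsilon_S\bar\epsilon_{S'}\langle U^k\psi_S,\psi_{S'}\rangle$. The numbers $\langle U^k\psi_S,\psi_{S'}\rangle$ are non-negative, are $O(q^{-2})$, and have sum at most $1$. Hence $\langle U^kF,F\rangle$ has variance $O(q^{-2})$. Its mean is $c_\psi\E|\epsilon|^2$ for $k=0$, and lies in $[0,r_{|k|}]$ for $k\ne0$. By Parseval's identity and Lemma \ref{lem:returns},
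\[
\E\,\big\|\Phi_{n_0}*\sigma_F-c_\psi\E|\epsilon|^2\big\|_2^2\ll n_0q^{-2}+q^{-1/4}\longrightarrow0 .
\]

\smallskip\noindent\emph{The range $n_0\le n\le q^{2/c_1}$.}
Take $L=\lfloor q^{1/20}\rfloor$, the cut-off of Proposition \ref{prop:large}, and $R(\theta)=(1-e(\theta))/2$. Let $n\le k\le5n$ and let $s$ be attached to $k$. Outside the exceptional set of Lemma \ref{lem:late},
\[
\AAA U^kR(U)F(\Lambda)=\frac12\sum_{j=-1}^{2L}\big(G_j(s)-G_{j+1}(s)\big)\,F(V^{k-j}\omega)+O(qL/n),
\]
where $G_{-1}=0$. By Lemma \ref{lem:returns}, outside a further set of measure $O(Lq^{-1/4})$ no two of the points $V^{k-j}\omega$ lie in the same square. The values $F(V^{k-j}\omega)$ are then independent and have zero mean. So the main term has second moment, with respect to the $\epsilon_S$, at most
\[
\frac14\sum_j|G_j(s)-G_{j+1}(s)|^2=\int_\T\sin^2(\pi\theta)\,|G(s,\theta)|^2\,d\theta .
\]
The errors $LN^{-1/4}$, $Lq^{-1/4}$ and $(qL/n)^2$ are all $O(L^{-2})$. Averaging over $k$ and $s$ and using Proposition \ref{prop:large}, we find
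\[
\E\,\frac1n\sum_{k=n}^{5n}\|\AAA U^kR(U)F\|_2^2\ll L^{-1-\eta}.
\]
By Lemma \ref{lem:criterion} and \eqref{commutator} we get $\E\,\|R\cdot(\Psi_n*\sigma_F)\|_1\ll L^{-\eta/4}$. There are $O(\log q)$ values of $n$ in this range, and $R$ vanishes only at $0$. Hence the sum over this range tends to zero in measure.

\smallskip\noindent\emph{The range $n>q^{2/c_1}$.}
Here Proposition \ref{prop:blocks} applies to $F$ with $L=\lfloor n^{c_1}\rfloor$, for every choice of the $\epsilon_S$. By Markov's inequality the complement of $\GGG_L(F)$ has Lebesgue measure $O(L^{-\eta/16})$. Summing over $n$, we see that outside a set of measure $O(q^{-c})$ the sum over this range has $L^1$ norm $O(q^{-c})$.
\end{proof}

We have reached the main result of the paper.

\begin{thm}\label{thm:main}
The system $(\Omega,\lambda,V)$ has countable Lebesgue spectrum. That is, on the functions of zero mean in $L^2(\Omega,\lambda)$, the operator $f\mapsto f\circ V$ is unitarily equivalent to the direct sum of countably infinitely many copies of the multiplication by $e(\theta)$ on $L^2(\T,d\theta)$.
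\end{thm}

\begin{proof}
By Theorem \ref{thm:ac} the operator is equivalent to the multiplication by $e(\theta)$ on a direct integral $\int_\T^\oplus\mathcal H_\theta\,d\theta$ of separable Hilbert spaces, some of which might be trivial. We have to show that $\dim\mathcal H_\theta=\infty$ for almost every $\theta$.

Fix $d\ge1$ and take $d$ independent copies $F^1,\dots,F^d$ of $F_q$, with $\epsilon=\pm1$. Let $F^i(\theta)\in\mathcal H_\theta$ represent $F^i-\int F^id\lambda$. By Proposition \ref{prop:flat}, $\|F^i(\theta)\|^2$ tends to $c_\psi$ in measure. For $i\ne j$ and $\zeta^4=1$ the proposition also applies to $(F^i+\zeta F^j)/2$, and gives the limit $c_\psi/2$ for each $\zeta$. By polarisation, $\langle F^i(\theta),F^j(\theta)\rangle$ tends to $0$ in measure. So the Gram matrix of $F^1(\theta),\dots,F^d(\theta)$ tends in measure to $c_\psi$ times the identity. This matrix is singular wherever $\dim\mathcal H_\theta<d$, hence the set of such $\theta$ has measure zero.
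\end{proof}

\section{Relations with \cite{bdi}}\label{sec:relations}

The Poincar\'e map $\PPP_h$ of \cite{bdi} records the crossings of a horocycle with the sides of the Farey tessellation, and preserves an infinite measure. Section 7 of \cite{bdi} describes between which of these crossings the horocycle passes through the section $\Omega$. The map $V$ is what one obtains by recording only these passages, and Theorems \ref{thm:decay} and \ref{thm:main} concern the dynamics at these times.

We do not determine the spectrum of $\PPP_h$ itself. For that section, a displacement of the initial point creates new returns when the horocycle becomes tangent to a side of the tessellation. Such a tangency is a quadratic condition on a pair of primitive vectors, and we know no substitute for the sieve of Proposition \ref{prop:small} in this situation. We also leave open whether the correlations of smooth observables under $V$ are square summable.

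\appendix

\section{Proof of Lemma \ref{lem:ergodic}}\label{app:ergodic}

We use M.~Ratner's estimate (\cite{ratner-rate}): if $F\in L^2(X,\mu)$ has zero mean, then
\[
|\langle F\circ h_t,F\rangle|\ll|t|^{-c}\,\|F\|_*^2\qquad(|t|\ge1),
\]
where $\|F\|_*$ is the $L^2$ Sobolev norm of order three along the group of rotations.

Let $F:=\varphi(\omega)-\int\varphi\,d\lambda$ on $Y$, and $F:=0$ on $X\setminus Y$. We claim that for a rotation $\gamma$ by an angle at most $\varepsilon<1$
\begin{equation}\label{rotation}
\|F\circ\gamma-F\|_{L^1(\mu)}\ll\beta\,(j+1)\,\varepsilon^{1/4}.
\end{equation}
Let $T=\varepsilon^{-1/4}$. We may assume that $j+2\le T/10$, since otherwise the claim is trivial. Outside a set of measure $O(1/T)$, the triangle $\Delta_T$ contains at least $j+2$ primitive vectors. The value of $F$ is then determined by the abscissae of the first $j+2$ of them, and by whether $\Delta_1$ contains one. Outside a further set of measure $O(\varepsilon T^2)$, no primitive vector enters or leaves $\Delta_T$ or $\Delta_1$ under $\gamma$. The order of the vectors is preserved, and their abscissae change by $O(\varepsilon T)$. This proves \eqref{rotation}.

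Smoothing $F$ along the rotations at scale $\varepsilon$ gives a bounded function of zero mean with $\|\cdot\|_*\ll\varepsilon^{-3}$. Therefore
\[
|\langle F\circ h_t,F\rangle|\ll\beta\,(j+1)\,\varepsilon^{1/4}+\varepsilon^{-6}|t|^{-c}.
\]
Taking for $\varepsilon$ a small negative power of $|t|$ and integrating, we get
\[
\Big\|\avg_{0\le t\le T}F\circ h_t\Big\|_2^2\ll\beta\,(j+1)\,T^{-c}\qquad(T\ge1).
\]
For $\Lambda\in Y$, the lattice $h_t\Lambda$ lies in $Y$ exactly when $t\in(t_k-1,t_k]$ for some $k$, and then its first coordinate is $V^k\omega$. Hence
\[
\int_0^TF(h_t\Lambda)\,dt=\sum_{k:\,0\le t_k<T}\Big(\varphi(V^k\omega)-\int\varphi\,d\lambda\Big)+O(1).
\]
For $T=\pi^2m/3$, the number of terms differs from $m$ by $O(\sqrt m)$ in $L^2$, by \eqref{moments}. This proves the first claim. For the second take $j=0$ and $g=1$, and note that $|\avg_{0\le k<m}e(k\theta)|\gg1$ when $\|\theta\|\le1/(2m)$.\qed

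\section{Proof of Proposition \ref{prop:bilinear}}\label{app:bilinear}

We use D.~Dolgopyat's method (\cite{dolgopyat}), in the form of an induction on scales due to S.~Dyatlov and L.~Jin (\cite{dyatlov-jin}). The cancellation at each scale is produced by primitive lattice points. These may be missing, either because the lattice is far in the cusp or because the lattice points are not primitive. We show that it is exponentially unlikely that this happens at half of the scales.

The cusp is handled by the following standard lemma (see \cite{emm,athreya}), whose proof we recall. Let $g_t=\operatorname{diag}(e^t,e^{-t})$, and let $\alpha(\Lambda)$ be the maximum of $|w|^{-1/2}$ over $w\in\Lambda\setminus\{0\}$. By Siegel's formula $\alpha\in L^1(\mu)$.

\begin{lem}\label{lem:cusp}
For every $\delta>0$ there exist $\alpha_0,\delta'>0$ such that for all $T\ge1$
\[
\mu\big\{\Lambda\,:\,|\{t\in[0,T]:\alpha(g_t\Lambda)>\alpha_0\}|>\delta T\big\}\ll_\delta e^{-\delta'T}.
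\]
\end{lem}

\begin{proof}
Let $u_x$ be the upper triangular unipotent matrix with entry $x$, and let $g=\operatorname{diag}(q^{1/2},q^{-1/2})$ with $q$ a large integer. For every $w\ne0$ we have $\int_0^1|gu_xw|^{-1/2}dx\ll q^{-1/4}|w|^{-1/2}$. Up to sign, a lattice has at most one primitive vector of length less than $1$. Since $gu_x=u_{qx}g$, we can therefore fix $q$ and $C$ such that
\[
\avg_{0\le d<q}\alpha(gu_{d/q}\Lambda)\le\alpha(\Lambda)/2+C\qquad\text{for all }\Lambda .
\]
Let $\Lambda_0$ have law $\mu$, and let $x=\sum_{k\ge1}d_kq^{-k}$ be uniform in $[0,1]$ and independent of $\Lambda_0$. Set $\Lambda_k:=gu_{d_k/q}\Lambda_{k-1}$. Then $u_x\Lambda_0$ has law $\mu$, and $g^ku_x\Lambda_0=u_{x'}\Lambda_k$ for some $x'\in[0,1]$. So it is enough to prove the analogous statement for the Markov chain $\Lambda_k$.

Given $C'>0$, let $Z_k$ be the number of $j<k$ with $\alpha(\Lambda_j)\ge C'+4C$. The sequence
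\[
(\alpha(\Lambda_k)+C')\,(4/3)^{Z_k}\,(1+C/C')^{-k}
\]
is a supermartingale. If $C'$ is large in terms of $\delta$, Markov's inequality shows that the probability of $Z_k\ge\delta k/2$ is exponentially small in $k$.
\end{proof}

By a dyadic decomposition and complex conjugation, it is enough to prove the proposition with the supremum restricted to $\theta\in[\vartheta,2\vartheta]\cap(0,1/2]$. We shall fix a small absolute constant $\gamma$ and then a large absolute integer $B$. In Steps 1 and 3, the implied constants do not depend on them unless this is indicated.

We may assume that $\vartheta|S|$ is large. Choose integers $r\ge0$ and $1\le b<B$ such that
\[
A:=\frac{|S|}{bB^r}\qquad\text{satisfies}\qquad B^{1/2}\le\vartheta A\le2B^{1/2}.
\]
Then $r$ is comparable to $\log_B(\vartheta|S|)$, and we need a bound which is exponentially small in $r$.

Let $\III_i$ and $\JJJ_i$ be the partitions of $(0,1]$ into $bB^{r-i}$ and into $B^i$ equal intervals respectively. For $0\le i\le r$, a \emph{box of level $i$} is a set $I\times J$ with $I\in\III_i$ and $J\in\JJJ_i$. Its area in the original coordinates is $A$. It has $B$ \emph{columns} $I'\times J$, with $I'\in\III_{i-1}$, and $B$ \emph{rows} $I\times J'$, with $J'\in\JJJ_{i+1}$. The columns of level $i$ are the rows of level $i-1$. We call a box \emph{good} if
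\begin{enumerate}
\item[(G1)] it contains at least $A/4$ points of $\Lambda^*$;
\item[(G2)] any two adjacent rows, and any two adjacent columns, contain together at most $A_0:=\max(1,\gamma/\vartheta)$ points of $\Lambda$.
\end{enumerate}

\subsection*{Step 1. Cancellation in a good box}

Fix $\theta$ and a function $\varphi$ with $|\varphi|\le1$. For a rectangle $I\times J$ set
\[
\NNN(I\times J):=\frac1{|I|}\,\sup_{z\in J}\,\max\Big\{\Big|\int_I\varphi(s)\,e(\theta\kappa(s,z))\,ds\Big|,\ \frac12\sup_{I'\subset I}\Big|\int_{I'}\varphi(s)\,e(\theta\kappa(s,z))\,ds\Big|\Big\},
\]
where $I'$ runs over subintervals. Consider a box with columns $C_1,\dots,C_B$, and let $\bar\NNN^2:=\avg_j\NNN(C_j)^2$. We claim that \emph{every row has $\NNN\le\bar\NNN$, and if the box is good some row has $\NNN\le(1-\gamma')\bar\NNN$}, where $\gamma':=\gamma^2/(2B)$.

For a row, the first term in the maximum contributes at most $\avg_j\NNN(C_j)\le\bar\NNN$. A subinterval consists of whole columns and at most two partial ones, and $\NNN(C_j)\le\sqrt B\,\bar\NNN$. So the second term contributes at most $(1/2+2/\sqrt B)\bar\NNN\le3\bar\NNN/4$. This proves the first claim.

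Suppose now that the box is good. Call a row or a column \emph{light} if it contains at most $\gamma/\vartheta$ points of $\Lambda$. By (G2), at least one of any two adjacent rows or columns is light. Choose a light row among the first two, a light row among the last two, and a light column $C_{j_1}$ among the first two. For a light column $C_j$ with $j>j_1$, let $k(j)$ be the number of primitive points strictly between the two rows and strictly between $C_{j_1}$ and $C_j$. The first value of $k(j)$ is at most $A_0$, consecutive values differ by at most $A_0$, and the last value is at least $A/4-4A_0$. We have $\theta A_0\le1/2$ and $\theta A\ge B^{1/2}$. Hence there is a light column $C_{j_2}$ with
\begin{equation}\label{quarter}
1/4\le\theta\,k(j_2)\le3/4 .
\end{equation}

Let $a_j(z)$ be the mean of $\varphi(s)e(\theta\kappa(s,z))$ over the base of $C_j$, and let $a(z):=\avg_ja_j(z)$. Assume that both chosen rows have $\NNN>(1-\gamma')\bar\NNN$. Then $\bar\NNN>0$, and the rows contain heights $z_1<z_2$ with $|a(z_l)|>(1-\gamma')\bar\NNN$. Since $\avg_j|a_j(z_l)|^2\le\bar\NNN^2$, both
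\[
\sum_j|a_j(z_l)-a(z_l)|^2\qquad\text{and}\qquad\sum_j\big(\NNN(C_j)^2-|a_j(z_l)|^2\big)
\]
are at most $2B\gamma'\bar\NNN^2=\gamma^2\bar\NNN^2$. In particular $|a_j(z_l)-a(z_l)|\le\gamma\bar\NNN$ and $\NNN(C_j)\le2\bar\NNN$ for all $j$.

For $j\in\{j_1,j_2\}$, the function $s\mapsto\kappa(s,z_2)-\kappa(s,z_1)$ increases by at most $\gamma/\vartheta$ across $C_j$. Let $\kappa_j$ be its value at the left end of $C_j$. Summation by parts, with the bound on the partial integrals contained in $\NNN(C_j)$, gives $a_j(z_2)=e(\theta\kappa_j)\,a_j(z_1)+O(\gamma\bar\NNN)$. Therefore
\[
a(z_2)=e(\theta\kappa_j)\,a(z_1)+O(\gamma\bar\NNN)\qquad\text{for both }j=j_1\text{ and }j=j_2 .
\]
Since $\kappa_{j_2}-\kappa_{j_1}=k(j_2)+O(\gamma/\vartheta)$, we conclude that $e(\theta k(j_2))=1+O(\gamma)$. We fix $\gamma$ so small that this contradicts \eqref{quarter}, and the claim is proved.

\subsection*{Step 2. Induction on scales}

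For $(s,z)\in(0,1]^2$ let $\varrho_i(s,z)\in[0,1]$ be the ratio $\NNN^2/\bar\NNN^2$ for the row of level $i$ which contains $(s,z)$, with $0/0=0$. Let $Z(s,z)$ be the number of levels at which the box containing $(s,z)$ is good. We have $\NNN\le1$. Unwinding the definition of the $\varrho_i$ from level $r$ down to level $0$, we get
\[
\Big|\int_0^1\varphi(s)\,e(\theta\kappa(s,z))\,ds\Big|^2\le\int_0^1\prod_{i=0}^r\varrho_i(s,z)\,ds .
\]
Fix $s$ and regard $z$ as a uniform random variable. Then $\varrho_i$ is $\JJJ_{i+1}$-measurable, and the goodness of the box of level $i$ is $\JJJ_i$-measurable. By Step 1, the conditional mean of $\varrho_i$ given $\JJJ_i$ is at most $1-\gamma'/B$ when this box is good. Hence $(1-\gamma'/B)^{-Z}\prod_i\varrho_i$ has mean at most $1$. It follows that
\[
\Theta_S(\theta)^2\le(1-\gamma'/B)^{r/2}+|\{(s,z):Z(s,z)<r/2\}| .
\]
The right-hand side does not depend on $\theta$. It remains to show that $Z<r/2$ has exponentially small probability when $\Lambda$, $s$ and $z$ are all random.

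\subsection*{Step 3. Most levels are good}

We say that a rectangle $S'=I\times J$ has \emph{shape} $t$ if $|I|/|J|=B^{t-r}/b$. With $|S'|$ its area in the original coordinates, the number
\[
\Delta(t):=\log_B\big(D(S')^2/|S'|\big)
\]
depends only on $t$ and $\Lambda$. Indeed $|S'|^{1/2}/D(S')$ is the least supremum norm of a non-zero lattice vector, after the unimodular diagonal map which turns $S'$ into a square. In particular $\Delta$ is $1$-Lipschitz, and it is non-negative by Minkowski's theorem. Boxes of level $i$ have shape $2i$. We call the level $i$ \emph{regular} if
\[
\Delta(t)\le(1+|t-2i|)/100\qquad\text{for all }t\in[-1,2r+1].
\]
Let $E:=\{t\in[-1,2r+1]:\Delta(t)>1/200\}$. If regularity fails at $t$, then $E$ contains an interval of length $(1+|t-2i|)/200$ which contains $t$. So the Hardy-Littlewood maximal function of $1_E$ is at least an absolute constant on $[2i,2i+1]$. By the maximal inequality, the number of irregular levels is $O(|E|)$. At the shapes in $E$, the rescaled lattice has a vector of norm less than $B^{-1/400}$. By Lemma \ref{lem:cusp}, if $B$ is large, there are at most $r/4$ irregular levels outside a set of lattices of measure exponentially small in $r$.

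At a regular level, (G2) holds. Indeed the union $S'$ of two adjacent rows or columns has
\[
|S'|\le D(S')^2\le2AB^{-1+1/50}\le4B^{-0.48}/\vartheta .
\]
By Lemma \ref{lem:count} it contains at most one point if $D(S')<1$, and $O(D(S')^2)$ points otherwise. For large $B$ this is at most $A_0$.

We turn to (G1). A box of a regular level has $D\le A^{1/2}B^{1/200}\le AB^{-0.24}$. By Lemma \ref{lem:count}, the number of its lattice points which lie in no $p\Lambda$ with $p\le B^{1/10}$ is at least
\[
0.54\,A-O(AB^{-0.14})\ge A/2 .
\]
For $\ell\ge1$ let $X_{i,\ell}$ be the number of non-zero lattice points, in the box of level $i$ containing $(s,z)$, which lie in $p\Lambda$ for some prime with $B^{\ell/10}<p\le B^{(\ell+1)/10}$. Let $E_{i,\ell}$ be the event $X_{i,\ell}>AB^{-\ell/20}$. Since $\sum_\ell B^{-\ell/20}\le1/4$, the box is good if $i$ is regular and none of the $E_{i,\ell}$ occurs. By Siegel's formula $E_{i,\ell}$ has probability $O(B^{-\ell/20})$. So we may ignore all the events with $\ell>r/10$, at a cost $O(rB^{-r/200})$.

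Now fix $\Lambda$ and $s$. Let $i\ge r/10$ be regular and let $\ell\le r/10$. The event $E_{i,\ell}$ is $\JJJ_i$-measurable. Conditionally on $\JJJ_{i-\ell}$, the box is uniformly distributed among $B^\ell$ boxes. Their union $S'$ is a rectangle of area $AB^\ell$ and shape $2i-\ell$, so $D(S')^2\le AB^{\ell+\ell/50}$. By Lemma \ref{lem:count} it contains $O(1+D(S')^2/p^2)$ points of $p\Lambda$. Summing over the primes, we find that the conditional mean of $X_{i,\ell}$ is at most a constant times
\[
B^{(\ell+1)/10-\ell}+AB^{\ell/50-\ell/10}\ll AB^{-0.08\ell}.
\]
For large $B$, the conditional probability of $E_{i,\ell}$ given $\JJJ_{i-\ell}$ is therefore at most $B^{-\ell/50}$.

Suppose that for at least $r/10$ regular levels $i\ge r/10$ some $E_{i,\ell}$ with $\ell\le r/10$ occurs. Take the largest such $i$ with a corresponding $\ell$, then the largest such level not exceeding $i-\ell$, and so on. We obtain disjoint intervals of integers $(i-\ell,i]$, of total length at least $r/10$, for which all the events $E_{i,\ell}$ occur. For a given family of intervals, successive conditioning shows that this has probability at most $B^{-r/500}$. There are at most $3^r$ families, so for $B\ge6^{500}$ the total probability is at most $2^{-r}$.

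Outside the exceptional events which we have listed,
\[
Z\ge(r+1)-(r/10+1)-r/4-r/10\ge r/2 .
\]
This completes the proof.\qed

\end{document}
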